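\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{MProposition}{Main Proposition}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\cE{\mathcal E}
\def\cU{\mathcal U}
\def\dist{\operatorname{dist}}
\def\vol{\operatorname{vol}}
\def\Per{\operatorname{Per}}

\title[Analytic and polynomial hyperbolic Bernoulli flows]
{Analytic hyperbolic Bernoulli flows on every manifold, and polynomial ones on spheres and tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed connected real-analytic manifold of dimension at least three we construct a real-analytic volume preserving Bernoulli flow whose Lyapunov exponents, except the one along the flow, are nonzero. In particular, every such manifold carries analytic Bernoulli diffeomorphisms arbitrarily close to the identity. On round spheres and flat tori we obtain ergodic hyperbolic divergence free vector fields given by polynomials and by trigonometric polynomials, respectively.
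\end{abstract}

\maketitle

\section{Introduction}

In 1979 A.~Katok proved that every compact surface carries an area preserving $C^\infty$ Bernoulli diffeomorphism with nonzero Lyapunov exponents \cite{K}. Later work showed that topology does not restrict such behavior in higher dimensions either. Every closed connected manifold of dimension at least three carries a Bernoulli diffeomorphism (Brin, Feldman and Katok \cite{BFK}), a hyperbolic Bernoulli diffeomorphism (Dolgopyat and Pesin \cite{DP}) and a hyperbolic Bernoulli flow (Hu, Pesin and Talitskaya \cite{HPT}). Hu and Talitskaya \cite{HT} found hyperbolic diffeomorphisms with countably many ergodic components near the identity of a four dimensional manifold. Chen, Hu and Yang \cite{CHY} did so on all manifolds of dimension at least five.

These are $C^\infty$ results. An arbitrary manifold is reached by mapping a ball onto it, and the system has to be infinitely flat on the boundary of the ball. On surfaces, analytic versions were obtained by Gerber \cite{Ge} and by Lewowicz and Lima de S\'a \cite{LL}; see also \cite{Be}. In higher dimensions the analytic Bernoulli systems in the literature live, as far as we know, on special manifolds. See \cite{FK} for a discussion of the difficulties of the analytic category. In this paper we prove the analytic version of the theorem of \cite{HPT}, and hence of \cite{BFK}. The construction involves no infinite process, and it even produces polynomial vector fields.

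Our main tool is a plug in the spirit of Wilson \cite{W}. Its holonomy rotates a ball and fixes everything outside the ball. This map is discontinuous, yet the vector field is analytic near its zeros, which form a sphere of codimension two. In suitable coordinates the ball is a very thin box and the rotation permutes its axes. We insert many such boxes, in general position, into a background flow. The return map to the boxes is then uniformly hyperbolic. Hyperbolicity and ergodicity persist under perturbations that vanish to a fixed finite order on the zero set and satisfy finitely many further conditions. This leaves enough room for the Weierstrass theorem. The idea of reaching analytic examples through conditional stability is due to Gerber \cite{Ge}.

Two points require most of the work. First, the Euler characteristic may force us to use isolated zeros. We take them of Lorenz type \cite{GW}. Behind such a zero the expanded directions point every way, so we add plugs which sort them into narrow sectors. Second, the discontinuities of the return map are closed hypersurfaces, so they are somewhere tangent to the invariant cones. Thus the alignment assumed in the local ergodic theorems \cite{SC,LW} fails. We keep from those proofs the estimate for neighborhoods of the singularities, and use it to show that each ergodic component has finite perimeter. Hyperbolicity then bounds the perimeter by the area of the misaligned part of the discontinuities, which we can make small.

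Unlike the maps in \cite{DP,HT}, our diffeomorphisms near the identity belong to a flow and have one zero exponent. We do not know how to remove it in the analytic category.

\section{Statement of Results}

Throughout, $M$ is a closed connected manifold of dimension $n=q+1\ge3$, and a volume is a smooth positive density. A volume preserving flow is \emph{hyperbolic} if at almost every point exactly one Lyapunov exponent is zero.

\begin{TheoremA}
Let $M$ and the volume $\mu$ be real-analytic. There is a real-analytic flow $\varphi^t$ on $M$ with the following properties:
\begin{enumerate}
\item $\varphi^t$ preserves $\mu$;
\item almost every point has one positive and $n-2$ negative Lyapunov exponents;
\item $\varphi^t$ is Bernoulli for every $t\ne0$.
\end{enumerate}
\end{TheoremA}

As $t\to0$, the Bernoulli diffeomorphisms $\varphi^t$ tend to the identity uniformly on a complex neighborhood of $M$.

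\begin{TheoremB}
Let $M\subset\R^D$ be an oriented smooth submanifold with a volume $\mu$. There are a polynomial $(n-2)$-form $\beta$ on $\R^D$ and a polynomial $p$, positive on $M$, such that the vector field $X$ given by $\iota_X\mu=d\beta|_M$ has the following properties:
\begin{enumerate}
\item the flow of $X$ preserves $\mu$, and is ergodic and hyperbolic;
\item the flow of $pX$ preserves $\mu/p$, and is Bernoulli and hyperbolic.
\end{enumerate}
\end{TheoremB}

For the round sphere $S^n\subset\R^{n+1}$ the fields $X$ and $pX$ are polynomial. For the flat torus $(S^1)^n\subset\R^{2n}$ they are trigonometric polynomials.

From now on, forms on $M$ are twisted by the orientation bundle. A closed $q$-form $\eta$ defines a $\mu$-preserving vector field by $\iota_X\mu=\eta$, and a change of $\mu$ is a change of time. So the orbits, the holonomy maps, ergodicity and hyperbolicity depend only on $\eta$. Holonomy preserves the measure $|\eta|$ on transversals.

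\section{Construction}

We derive both theorems from the Main Proposition of the next section, whose notation we use. In Theorem A we regard $M$ as an analytic submanifold of some $\R^D$ (see \cite{Gr}).

Take a polynomial map $\Phi'$ which is $C^1$ close to $\Phi$. Since $\Phi$ is a local diffeomorphism near $Z'$, there is a diffeomorphism $G$ close to the identity with $\Phi'=\Phi\circ G$ near $G^{-1}Z'$, and $g\circ\Phi'$ vanishes only on $G^{-1}Z'$. After pulling everything back by $G$ we may assume that $\Phi$ is polynomial. Put $\hat g=g\circ\Phi$.

Fix a large integer $j$ and a polynomial form $\beta_j$ which agrees with $\beta_*$ to order $j$ along $g^{-1}(0)$. If $M$ is oriented, let $\mathfrak o$ be its orientation. Otherwise take an analytic section $\mathfrak s$ of the orientation bundle which is close on $Z'$ to the orientation in (2), and let $\mathfrak o=\mathfrak s/\sqrt{\mathfrak s^2+\hat g^j}$. In both cases $\beta-\mathfrak o\,\Phi^*\beta_j$ vanishes to order $j$ along $Z'$. Hence
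$$
\gamma_0'=\hat g^{-N}(\beta-\mathfrak o\,\Phi^*\beta_j),\qquad
\gamma_i'=\hat g^{-N}\gamma_i\quad(1\le i\le\ell)
$$
are $C^{N+1}$ forms on $M$. Approximate them in $C^{N+1}$ by forms $\gamma_i''$ which have the same $N$-jets on the finite set $O$. We take the $\gamma_i''$ polynomial if $M$ is oriented and analytic otherwise. For $s$ in a small closed ball of $\R^\ell$ put
$$
\beta(s)=\mathfrak o\,\Phi^*\beta_j+\hat g^N\Bigl(\gamma_0''+\sum_{i=1}^\ell s_i\gamma_i''\Bigr).
$$
Then $d\beta(s)-\eta$ lies in $\cE$ and is uniformly close to $\sum s_i\,d\gamma_i$. By (4) and the stability of the degree, $F(d\beta(s)-\eta)=0$ for some $s$. By (3), the vector field $X$ of $d\beta(s)$ is ergodic and has the required exponents. Proposition~\ref{P7} gives a polynomial $p>0$ such that $pX$ is Bernoulli. This proves Theorem B.

For Theorem A it remains to conjugate by an analytic diffeomorphism which carries $\mu/p$ to a constant multiple of $\mu$. Moser's construction \cite{Mo} gives one, if his vector field is obtained by solving the Poisson equation for an analytic metric.

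\section{Main Proposition}

\begin{MProposition}
On any smooth $M$ there are a smooth $(n-2)$-form $\beta$, a closed submanifold $Z'$ of codimension two, a finite set $O\subset M\setminus Z'$ and an integer $N\ge2$ such that:
\begin{enumerate}
\item The form $\eta=d\beta$ vanishes exactly on $Z=Z'\cup O$.
\item There are a smooth map $\Phi:M\to\R^n$ and a polynomial $g\ge0$ with $Z'=\{g\circ\Phi=0\}$. The set $g^{-1}(0)$ is a compact submanifold, and near it $g$ is comparable to the square of the distance to it. Near $Z'$ the map $\Phi$ is a local diffeomorphism and $\beta=\Phi^*\beta_*$, where $\beta_*$ agrees along $g^{-1}(0)$, to any given order, with a polynomial form. Here a neighborhood of $Z'$ is suitably oriented, by the orientation of $M$ if one is given.
\item Let $\cE$ be the Banach space of closed $C^N$ forms of degree $q$ whose $(N-1)$-jet vanishes on $Z$. There are a neighborhood $\cU$ of $0$ in $\cE$ and a continuous map $F:\cU\to\R^\ell$ with the following property. If $\zeta\in\cU$ is smooth and $F(\zeta)=0$, then the flow of $\eta+\zeta$ is ergodic, with one positive and $n-2$ negative exponents.
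\item There are smooth forms $\gamma_1,\dots,\gamma_\ell$ supported in $M\setminus Z$ such that $s\mapsto F(\sum s_i\,d\gamma_i)$ is a local diffeomorphism of $\R^\ell$ fixing $0$.
\end{enumerate}
\end{MProposition}

If $4$ divides $\chi(M)$, in particular if $n$ is odd, the proof gives $\ell=0$.

\begin{proof}[Proof of Main Proposition]
We use three kinds of zeros, which are described in Section 8. Near each of them there is a function $\tau$ increasing along nonconstant orbits. The transversal $\{\tau=0\}\setminus Z$ is called the \emph{middle section}. It has \emph{incoming} coordinates, constant along orbits in $\{\tau\le0\}$, and \emph{outgoing} coordinates, constant along orbits in $\{\tau\ge0\}$. The passage $J$ from the first to the second is as follows.
\begin{itemize}
\item \emph{Lorenz point.} $J$ sends $(\omega,H)\in S^{q-1}\times\R$ to $z=\rho\omega\in\R^q$, where $\rho=|H|^{1/q}$. There are two outgoing copies of $\R^q$, one for each sign of $H$.
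\item \emph{Saddle along $\Sigma^{n-2}$.} There are two incoming and two outgoing copies of $\Sigma\times\R$, with last coordinate $H$. $J$ sends each incoming half $\{\pm H>0\}$ to an outgoing half by the identity.
\item \emph{Plug of radius $r$.} $J(x)=Rx$ for $|x|<r$ and $J(x)=x$ for $|x|>r$. Here $R\in SO(q)$ is a fixed matrix which permutes the coordinate axes cyclically.
\end{itemize}
The hypersurfaces $H=0$ and $|x|=r$ are called \emph{cuts}. An orbit which reaches a cut converges to $Z$. By Lemma~\ref{L8.3}, which also fixes $N$, a small $\zeta\in\cE$ leaves $J$ unchanged and makes $C^2$ small changes in the holonomies before and after it, also on the cuts.

A plug is inserted in a flow box with coordinates $(x,t)$ in which $\eta=dx:=dx_1\wedge\dots\wedge dx_q$. This refers to an orientation of the box, which is that of $M$ if $M$ is oriented. Replacing $t$ by $-t$, we can make the chart preserve or reverse orientation as we wish. We call this the \emph{sign} of the plug. The rotation is $R$ or $R^{-1}$ according to the sign.

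\smallskip
\emph{Construction of the Lorenz points and saddles.}
If $n$ is odd we use none. If $n$ is even, write $\chi(M)=-2\chi(\Sigma)-e$, where $0\le e\le3$ and $\Sigma\subset\R^q$ is a compact regular zero set of a polynomial. This is possible because disjoint unions of boundaries of balls and of genus two handlebodies realize all even Euler characteristics, and can be approximated by such zero sets. In disjoint charts place $e$ Lorenz points, forming the set $O$, and two copies of the saddle along $\Sigma$. For the two saddles use charts of opposite orientations.

A Lorenz point has index $-1$, and a saddle contributes $-\chi(\Sigma)$. By Hopf's theorem the vector field extends to the rest of $M$ without zeros. The relation $d\beta\ne0$ is open and ample: on each principal subspace of the space of $1$-jets, its complement is empty or affine of codimension $n-1\ge2$. Such relations satisfy the relative $h$-principle, by Gromov's theorem \cite[Chapter 18]{EM}. So the primitives of the local models extend to a form $\beta$ with $d\beta\neq0$ elsewhere.

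Fix neighborhoods $U'\Subset U$ of these zeros inside the local models, with $U'$ compact and $U$ open, both given by bounds on $|H|$ and $|\tau|$.

\smallskip
\emph{Construction of the sorting plugs and of $F$.}
Consider one of the two outgoing separatrices $z=0$ of a Lorenz point. Inside $U'$ we insert plugs on $q$ successive levels of $\tau$. They are indexed by words $w$ of length less than $q$ in the letters $0,1$.

Suppose that for the words $w$ of length $j-1$ we have isometries $G_w$ of $\R^q$ such that the points $p_w=G_w(0)$ are distinct; we start with $G_\emptyset=\mathrm{id}$. On level $j$ choose small disjoint closed balls, the one with index $w$ having $p_w$ on its boundary. Its inward normal at $p_w$ is to be the image under $DG_w$ of the $j$th basis vector. Insert a plug there, in such a position that its rotation $R_w$ moves $p_w$. Put $G_{w0}=G_w$ and $G_{w1}=R_wG_w$. We take the radii $r_w$ pairwise different. On the second separatrix we use the same radii and the opposite signs.

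Pulled back to the coordinate $z$, the cut of plug $w$ is the zero set of
\begin{equation}\label{uw}
u_w(z)=|z|^2-2r_wz_j .
\end{equation}
Thus the small $z$ which follow a word $w$ of length $q$ fill, up to an angle $O(|z|)$, a closed orthant $\mathcal O_w$.

For small $\zeta$, pull back the same defining function by the perturbed holonomy. At the earlier plugs use the branches of $J$ prescribed by $w$, extended across the cuts. We get a function $u_w^\zeta$ which is $C^2$ close to $u_w$ near $0$. Let $F(\zeta)$ be the list of all the numbers $u_w^\zeta(0)$. It is continuous by Lemma~\ref{L8.3}. Take $\gamma_w$ supported near a short arc of the orbit that arrives at $p_w$, such that $d\gamma_w$ pushes this orbit in the direction normal to the cut. The Jacobian matrix in (4) is then triangular with nonzero diagonal. This proves (4), as no later step changes anything in $U'$.

We call the flow obtained so far the \emph{background}.

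\smallskip
\emph{Construction of the layers.}
Choose a finite disjoint union $S\subset M\setminus U'$ of closed transversal discs, and smaller concentric closed discs, called \emph{cores}. We require that each point of $M\setminus U$ lie on an orbit arc in $M\setminus U'$ which crosses the interiors of two different cores. To get this, cover $M\setminus U$ by flow boxes, cover their transversals by small discs, slide these apart along the flow, and double each of them. On $S$ we use coordinates in which $|\eta|$ is the Lebesgue measure.

A \emph{route} is an orbit segment, with ends on $S$ or on middle sections, which meets the interiors of the cores at most at its ends. We allow broken segments: on reaching a cut, a route may go on by either one-sided limit of $J$. By the choice of $S$, a route passes through $U'$ at most once, the set of routes is compact, and no nontrivial route ends where it starts.

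If a route passes through the map $J$ of a Lorenz point, the number $\rho$ is its \emph{depth}. A threshold $\rho_0$ is fixed in Lemma~\ref{L5.3}. Routes of depth at most $2\rho_0$ are \emph{deep}. Routes with no depth, or of depth at least $\rho_0$, are \emph{regular}. By compactness, the holonomies of regular routes are given by finitely many smooth embeddings of neighborhoods of compact sets. We call these \emph{branches}. The holonomy of a deep route is the map $J$ preceded and followed by a branch.

Cover the cores by the cubes of a fine grid. For each cube $Q$ take $q+1$ copies of the doubled cube $2Q\subset S$, and move all these copies to different levels of a thin flow box around $S$. We call them \emph{layers}, and identify them with subsets of $S$. By Lemma~\ref{L5.3} each layer has a rational frame $(e_1,\dots,e_q)$ of determinant one, with dual frame $(e^1,\dots,e^q)$, satisfying certain transversality estimates with a constant $K$. On each layer we use the norm for which its frame is orthonormal.

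\smallskip
\emph{Construction of the boxes.}
We now choose a small rational $\e$, then $\theta$ and $b$, then a small $\sigma$, and finally a large $k$. The requirements on $\e$ and $\sigma$ are listed in Lemmas~\ref{L5.2} and~\ref{L6.4}.

For each layer, tile $\R^q$ by a grid of translates of
$$
\Bigl\{\sum_{a=1}^q\sigma\e^{a-1}x_ae_a:\ |x|_\infty\le1\Bigr\}.
$$
Shift the grids by generic vectors proportional to $\sigma$. Then no point lies on the boundaries of all $q+1$ grids which belong to one cube. By rationality these grids have a common lattice of periods. So there is $\theta>0$, independent of $\sigma$, such that the parts $|x|_\infty<1-3\theta$ of their tiles still cover $\R^q$. In each layer keep the tiles which meet $Q$. If necessary add one more tile, so that the total number is even.

For $0<b<\theta/q$ put
$$
f(x)=b|x|^2+|x|_\infty,\qquad
f_k(x)=b|x|^2+\frac1k\log\sum_{a=1}^q\bigl(e^{kx_a}+e^{-kx_a}\bigr).
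$$
The \emph{box} in a tile is the smooth convex set $\{f_k<1-\theta\}$. As $k\to\infty$ it tends to the \emph{limit box} $\{f<1-\theta\}$. For large $k$ the boxes cover the cores. Take $b$ so small that the conormals of the faces of a limit box make angles less than $1/(2K)$ with the corresponding $\pm e^a$. The \emph{rounded part} of the boundary of a box is the set where the conormal makes an angle greater than $1/K$ with every $\pm e^a$. Since $Df_k\to Df$ away from the edges, the total area $\alpha_k$ of the rounded parts tends to $0$.

By Lemma~\ref{L8.2} we can insert at each box a plug, of either sign, whose cut is the boundary of the box and whose map $J$ on the box has the constant derivative
\begin{equation}\label{A}
Ae_a=\pm\e\,e_{a+1}\quad(a<q),\qquad Ae_q=\pm\e^{1-q}e_1 .
\end{equation}
All boxes have the same volume, so these plugs have the same radius. We give each sign to half of them. This defines $\eta$, and (1) holds.

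\smallskip
\emph{Construction of $\Phi$.}
A plug changes the form inside a ball only. So $\eta$ is still exact, and we can choose $\beta$ to agree near the zeros of each plug with the primitive given by Lemma~\ref{L8.1}.

The plugs and the saddles lie in closed balls with charts onto balls of $\R^n$. These balls may be taken disjoint, since an isotopy fixed near the saddles moves the plugs out of the charts of the saddles. They come in pairs with the same model and with charts of opposite orientations. Place one copy of the model for each pair in $\R^n$, with the zero sets in different hyperplanes $t=t_i$ far apart. The zero sets have the form $\{P_i(x)=0,\ t=t_i\}$, and we put $g=\prod_i\bigl(P_i(x)^2+(t-t_i)^2\bigr)$. Let $\beta_*$ be the primitive of the $i$th model near the $i$th zero set. Polynomial approximations of the separate models are combined by Hermite interpolation in $t$.

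Join the two balls of each pair by a tube compatible with their orientations, and thicken the result to a ball. We keep these larger balls disjoint. The two charts have opposite degrees. By Hopf's extension theorem they extend to a map of the larger ball to $\R^n$ which creates no new preimages of $g^{-1}(0)$ and equals a fixed point outside $g^{-1}(0)$ near the boundary. Extending by this constant we get $\Phi$. This proves (2).

\smallskip
Finally we take $\cU$ small, after all the other choices. Property (3) follows from Propositions~\ref{P5} and~\ref{P6}.
\end{proof}

\section{Hyperbolicity}

In Sections 5 and 6 we study the flow of $\eta+\zeta$, where $\zeta\in\cU$ is smooth and $F(\zeta)=0$. Let $\Omega$ be the disjoint union of the open boxes, regarded as parts of middle sections with their incoming coordinates. The first return map $T$ to $\Omega$ consists of the jump \eqref{A} followed by a \emph{flight} to the next box. It preserves $m=|\eta+\zeta|$, whose density lies between $1/2$ and $2$.

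The boxes cover the cores, so a flight cannot cross all the layers over a point of a core. By compactness, every flight is close to a route. A flight meets the plugs of the layers only where $J$ is the identity. Hence its holonomy is that of the route, with the branches changed by $C^2$ small amounts. We apply the words regular, deep and branch to flights as well.

Every flight ends in $\Omega$ or on a cut. The same holds backward in time, because the orbits issuing from $z=0$ end on cuts when $F(\zeta)=0$. Thus $T:\Omega\setminus\Gamma^+\to\Omega\setminus\Gamma^-$ is a diffeomorphism, where the closed sets $\Gamma^\pm$ consist of the points whose forward or backward flight runs into a cut. They are covered by countably many $C^2$ hypersurfaces.

\begin{Proposition}\label{P5}
Almost every point of $M$ has one positive and $n-2$ negative Lyapunov exponents.
\end{Proposition}

\begin{proof}
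Suppose that all iterates of $x\in\Omega$ are defined. Take a limit of the lines $DT^j(\R e_q)$ and a limit of the hyperplanes $DT^{-j}(\ker e^q)$ at $x$. By Lemma~\ref{L5.2}, the line is contracted by $DT^{-j}$ and the hyperplane by $DT^j$, both by a factor at most $2^{-j}$.

Almost every orbit crosses $\Omega$, and the mean return time is finite because $M$ has finite volume. Almost every $T$-orbit returns infinitely often to a compact subset of $\Omega$, where our norms are equivalent to a Riemannian one. So the action on $TM/\R X$ has one positive and $q-1$ negative exponents.
\end{proof}

For a covector $\xi$ let $\xi^\flat$ be its restriction to $\ker e^q$. Write $[v]=|e^q(v)|$ for vectors and $[\xi]=|\xi^\flat|$ for covectors. Put $\kappa=1/(2K)$. The \emph{unstable cone} is $[v]\ge\kappa|v|$, and the \emph{stable cone} is $[v]\le\kappa|v|/2$. A covector is \emph{steep} if $[\xi]>\kappa|\xi|$, and \emph{flat} otherwise.

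\begin{Lemma}\label{L5.2}
Let $\e<1/(24K^2)$. Let $y$ be a vector or a covector, and let $y'$ be its image under $T$.
\begin{enumerate}
\item If $[y]\ge\kappa|y|/4$, then $[y']\ge2\kappa|y'|$ and $|y'|\ge2|y|$.
\item If $[y']\le\kappa|y'|$, then $[y]\le\kappa|y|/4$ and $|y|\ge2|y'|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{A}, with $\tilde\xi=\xi\circ A^{-1}$,
\begin{equation}\label{jump}
|Av|\ge[v]/\e,\quad \dist(Av,\R e_1)\le\e|v|,\qquad
|\tilde\xi|\ge[\xi]/\e,\quad|\tilde\xi(e_1)|\le\e|\xi| .
\end{equation}
So (T1) below gives in both cases
$$
[y]/\e+|y'|\le K\bigl(\e|y|+[y']\bigr).
$$
In case (1) this yields $K[y']\ge|y'|+2K|y|$. In case (2) it yields $[y]/\e+|y'|/2\le K\e|y|$. The claims follow.
\end{proof}

\begin{Lemma}\label{L5.3}
One can choose $\rho_0$, the grid of cubes, the frames and $K\ge1$ such that the following holds. Let $B$ be the derivative of the holonomy of a route or a flight, and let $\xi=\xi'\circ B$.
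\begin{itemize}
\item[(T1)] If it goes from a layer to a layer, then
$$
|v|+|Bv|\le K\bigl(\dist(v,\R e_1)+[Bv]\bigr),\qquad
|\xi|+|\xi'|\le K\bigl(|\xi(e_1)|+[\xi']\bigr).
$$
\item[(T2)] Suppose it starts on a layer, and ends either on a background cut with conormal $\xi'$, or on a layer where $\xi'$ is within an angle $1/K$ of some $\pm e^a$. Then $|\xi(e_1)|\ge|\xi|/K$.
\item[(T3)] Suppose it ends on a layer, and starts either on a background cut with conormal $\xi$, or on a layer where $\xi$ is within an angle $1/K$ of some $\pm e^a$. Then $[\xi']\ge|\xi'|/K$.
\end{itemize}
\end{Lemma}

\begin{proof}
The first inequality in (T1) says that the graph of $B$ is uniformly transversal to the complementary subspace $\R e_1\oplus\ker e^q$. The second says the same about their annihilators, so it follows from the first.

\emph{Deep routes.} We carry frames to the middle section of a Lorenz point by holonomy. A point of $S$ is the start of at most one route to a Lorenz cut $H=0$, and the end of at most one route from $z=0$. In these two cases we require, respectively, that for all $a$
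\begin{equation}\label{fr}
dH(e_1)\ne0\ \text{ and }\ dH\wedge e^a\ne0;\qquad\qquad
e^a>0\ \text{ on }\ \mathcal O_w\setminus\{0\},
\end{equation}
where $w$ is the word of the route. At each point this defines a nonempty open subset of $SL(q,\R)$. By compactness there is a finite open cover of $S$, with a closed ball of frames for each member, on which \eqref{fr} holds uniformly. Each layer will lie in one member, and its frame will come from that ball.

Since $u_w^\zeta$ is $C^2$ close to \eqref{uw} and vanishes at $0$, the direction $\omega$ of a deep flight with word $w$ is close to $\mathcal O_w$. So for small $\rho_0$ the numbers $|dH(e_1)|$, $|dH\wedge e^a|$ and $e^a(\omega)$ are uniformly positive along deep routes and flights. This remains true for covectors close to $e^a$.

Write $v=(\dot\omega,\dot H)$. Then $\dot H=\pm q\rho^{q-1}\dot\rho$ and $DJ\,v=\dot\rho\,\omega+\rho\,\dot\omega$. Thus $|v|+|Bv|$ is comparable to $|\dot\omega|+|\dot\rho|$, while
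$$
\dist(v,\R e_1)\ge c|\dot\omega|-C\rho|\dot\rho|,\qquad
[Bv]\ge c|\dot\rho|-C\rho|\dot\omega| .
$$
This gives (T1). For covectors we have
\begin{equation}\label{cov}
\xi(\partial_H)=\pm\frac{\xi'(\omega)}{q\rho^{q-1}},\qquad
\xi(\dot\omega)=\rho\,\xi'(\dot\omega).
\end{equation}

We check (T2). If $\xi'$ is close to $\pm e^a$, then $|\xi'(\omega)|\ge c|\xi'|$. If the end lies on the cut of a sorting plug, then $\xi'=du^\zeta_w$. Along the ray through $\omega$ this function vanishes at $0$ and at $\rho$, and has second derivative at least $1$. Hence $\xi'(\omega)\ge\rho/2$. In both cases \eqref{cov} shows that $\xi$ makes an angle $O(\rho^{q-1})$ with $\pm dH$, and (T2) follows. For an end on the Lorenz cut itself, $\xi=dH$.

We check (T3). If $\xi$ is close to $\pm e^a$, then its restriction to the $\omega$ directions has norm at least $c|\xi|$. By \eqref{cov}, $|\xi'(\omega)|\le C\rho^q|\xi'|$. As $e^q(\omega)\ge c$, we get (T3). Now fix $\rho_0$, and with it the branches.

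\emph{Regular routes.} The branches are bi-Lipschitz, so each layer is joined by them to a number of layers that is bounded independently of the mesh. Here we count the identity as a branch between different layers in one flow box. If the mesh is small, no layer is joined to itself. For each pair of layers and each branch joining them, fix one value $B$ of the derivative. We require, for all $a$,
$$
e^a(Be_1)\ne0,\qquad |(e^a\circ B^{-1})\wedge e^q|^2\ne0 .
$$
Similarly, for each branch from a layer to a background cut, or from such a cut to a layer, fix one value $\nu$ of the transported conormal. We require $\nu(e_1)\ne0$ or $|\nu\wedge e^q|^2\ne0$, respectively.

Choose the frames one at a time. At each step a bounded number of polynomials in the new frame must not vanish. They come from a compact family of nonzero polynomials on $SL(q,\R)$ which does not depend on the mesh. So the maximum of the modulus of their product on the prescribed ball has a positive lower bound. Hence there is a rational frame for which all these quantities are bounded away from zero, independently of the mesh. If the mesh is small, the bounds extend from the fixed values of $B$ and $\nu$ to all values, and to small perturbations. This gives (T1)--(T3) for large $K$.
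\end{proof}

\section{Ergodicity}

We recall some facts of Pesin theory for a smooth hyperbolic volume preserving flow \cite{P,BP}. Almost every point has smooth weak stable and weak unstable manifolds, and belongs to an ergodic component of positive volume. The \emph{basin} of a component is the set of points whose forward orbits are equidistributed with respect to it. The following consequence of absolute continuity holds for almost every point $x$ of a basin.
\begin{itemize}
\item[(H)] Almost every point of the weak unstable manifold of $x$ is in the basin. Every arc which crosses the weak stable manifold of $x$ transversally meets the basin in a set of positive length.
\end{itemize}

For sets of finite perimeter we refer to \cite[Chapter 3]{AFP}. The perimeter $\Per$ is taken relative to the open set $\Omega$. Except in Lemma~\ref{L6.2}, the constants $c,C$ do not depend on $k$ or $\zeta$.

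\begin{Proposition}\label{P6}
If $k$ is large and $\cU$ is small, then the flow is ergodic.
\end{Proposition}

\begin{proof}
Suppose not. Then some basin meets $\Omega$ in a set $\Lambda$ with $0<m(\Lambda)\le m(\Omega)/2$. By Lemma~\ref{L6.3}, $\Per\Lambda\le C\alpha_k$. By the Poincar\'e inequality for convex sets, in each box either $\Lambda$ or its complement has measure at most $C\alpha_k$. By Lemma~\ref{L6.5} and invariance, the alternative is the same for all boxes. Hence $m(\Lambda)\le C\alpha_k$.

By Lemma~\ref{L6.4}, the weak stable manifold of a typical point of $\Lambda$ contains a graph over a ball of radius $\delta_0$ in $\ker e^q$, lying in one box. Consider the chords of this box parallel to $e_q$ over the concentric ball of radius $\delta_0/2$. By convexity their lengths are at least $c$. By (H) each of them meets $\Lambda$ in positive length. Those which lie almost entirely in $\Lambda$ form a set of $(q-1)$-measure at most $C\alpha_k$. On each of the others the indicator of $\Lambda$ has variation at least $1$. Therefore
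$$
c\,\delta_0^{q-1}-C\alpha_k\le\Per\Lambda\le C\alpha_k ,
$$
which is false for large $k$.
\end{proof}

In the next two lemmas $\Lambda$ is the intersection of a basin with $\Omega$.

\begin{Lemma}\label{L6.2}
$\Per\Lambda<\infty$.
\end{Lemma}

\begin{proof}
Consider the points where the flight which ends at $Tx$ meets middle sections, including its two ends. Let $\Delta(x)$ be their least distance, in incoming or outgoing coordinates, to the cuts and to the points $z=0$. Holonomy preserves the measure, and a point of a middle section lies on at most two flights. So $m\{\Delta<\delta\}\le C\delta$.

The weak unstable and stable manifolds of $x$ meet $\Omega$ in a curve and a hypersurface. Let $r^u(x)$ and $r^s(x)$ be the suprema of the radii of the compact intrinsic balls about $x$ in them which are tangent to the respective cones. These numbers are positive almost everywhere, by Lemma~\ref{L5.2}.

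Move from $x$ along an arc tangent to the unstable cone. As long as $T$ is defined, the trace of this motion on any middle section met by the flight is at most $C$ times longer than its image under $T$. This follows from (T1) and the bounds on the branches. So no cut is reached before the image has length $\Delta(x)/C$. The same argument applies to $T^{-1}$ and arcs tangent to the stable cone. Hence
$$
r^u(Tx)\ge\min\{2r^u(x),\Delta(x)/C\},\qquad
r^s(x)\ge\min\{2r^s(Tx),\Delta(x)/C\}.
$$
Iterate these inequalities and use Poincar\'e recurrence. We get $r^u(x),r^s(x)\ge\delta$ for almost every $x$ such that $\Delta(T^jx)\ge2C\delta\,2^{-|j|}$ for all $j\in\mathbb Z$. The remaining points have measure $O(\delta)$.

The two cones are constant on each box and meet only at $0$. So if $r^u(x),r^s(y)\ge\delta$ and $|x-y|\le c\delta$, the unstable curve of $x$ crosses the stable hypersurface of $y$ transversally. For typical $x$ and $y$, (H) then puts them in the same basin. Thus for every box $D$ and every small vector $v$,
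$$
\int_{D\cap(D-v)}|1_\Lambda(x+v)-1_\Lambda(x)|\,dx\le C|v| .
$$
This implies that $1_\Lambda$ has bounded variation in $D$.
\end{proof}

\begin{Lemma}\label{L6.3}
$\Per\Lambda\le C\alpha_k$.
\end{Lemma}

\begin{proof}
By De Giorgi's theorem, the perimeter is the area of the reduced boundary of $\Lambda$. This boundary is rectifiable, and at almost every point of its intersection with a $C^1$ hypersurface its conormal $\xi$ is conormal to that hypersurface. Let $\nu$ be its area measure multiplied by the density of $m$. Write $\nu=\nu_1+\nu_2$, where $\nu_1$ is the part on which $\xi$ is steep and $\nu_2$ is the part on which it is flat.

Outside $\Gamma^+$, the map $T$ preserves the reduced boundary. Since it preserves $m$, it multiplies $\nu$ by $|\xi\circ DT^{-1}|/|\xi|$. By Lemma~\ref{L5.2},
$$
2\nu_1(\Omega\setminus\Gamma^+)\le\nu_1(\Omega),\qquad
2\nu_2(\Omega\setminus\Gamma^-)\le\nu_2(\Omega).
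$$
As $\nu$ is finite, it follows that
\begin{equation}\label{per}
\nu(\Omega)\le2\nu_1(\Gamma^+)+2\nu_2(\Gamma^-).
\end{equation}

Take a $\nu_1$-typical point of $\Gamma^+$. Then $\tilde\xi=\xi\circ A^{-1}$ is the pullback of a conormal $\xi'$ of the cut on which the flight ends. By \eqref{jump}, $|\tilde\xi|\ge\kappa|\xi|/\e$ and $|\tilde\xi(e_1)|\le\kappa|\tilde\xi|$. So by (T2) the flight ends on the rounded part of a box. Moreover (T1) gives $|\xi|\le|\tilde\xi|\le2K|\xi'|$. Hence the injective map which sends our point to the end of its flight decreases area by a bounded factor only. Thus $\nu_1(\Gamma^+)\le C\alpha_k$.

Take a $\nu_2$-typical point of $\Gamma^-$. Its flat conormal $\xi'$ is the image of a conormal $\xi$ of the cut on which the flight starts. By (T3) the flight starts on the rounded part of a box, and (T1) gives $|\xi'|\le2K|\xi|$. Thus $\nu_2(\Gamma^-)\le C\alpha_k$. Now use \eqref{per}.
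\end{proof}

An \emph{$s$-graph of radius $r$} is the graph of a function on a ball of radius $r$ in $\ker e^q$ which lies in one box, is tangent to the stable cone, and has second derivative bounded by $1$.

\begin{Lemma}\label{L6.4}
If $\e$ and then $\sigma$ are small enough, there is $\delta_0>0$, independent of $k$ and $\zeta$, such that the weak stable manifold of almost every point contains an $s$-graph of radius $\delta_0$.
\end{Lemma}

\begin{proof}
The constants $c_i,C_i$ in this proof depend only on the choices made before $\e$.

\emph{Curvature.} Let $V$ be a graph tangent to the stable cone, with second derivative bounded by $L$, on which $T^{-1}$ is defined. We claim that the backward flight contracts $V$ by a bounded factor only, and gives a hypersurface of curvature at most $C_1(1+L)$. For branches this is clear. On a deep flight, $V$ reaches the coordinate $z$ uniformly transversal to the rays, by \eqref{fr}. So it is given there by $\rho=\rho(\omega)$, with $|D\rho|\le C_2\rho$ and $|D^2\rho|\le C_2\rho(1+L)$. Its preimage under $J$ is $H=\pm\rho(\omega)^q$, and the claim follows.

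By (T1), the hypersurface obtained is locally a graph of bounded slope over the span of $e_2,\dots,e_q$. The inverse of the jump \eqref{A} enlarges the base of this graph by $1/\e$ and multiplies its second derivative by $\e^{q+1}$. So for small $\e$ the bound $L$ is replaced by $(1+L)/4$. Following a typical backward orbit, we see that the weak stable manifold of almost every point contains some $s$-graph.

\emph{Cuts.} Let $V$ be an $s$-graph of radius $r\le\delta_0$. We find in it a subgraph of radius $c_1r$ which misses $\Gamma^-$. First consider the part of $\Gamma^-$ which comes from regular flights. The boxes in one layer are separated by gaps independent of $k$. So if $\delta_0$ is small, each branch and each layer contribute at most one box. Hence we have to avoid at most $C_3$ hypersurfaces, and it is enough to avoid each one at the cost of a fixed factor in the radius.

The image of a background cut is uniformly transversal to $V$, by (T3). For small $\delta_0$ it meets $V$ inside a thin slab, and we can avoid it.

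For the boundary of a box, pull $f_k$ back to the base of $V$. In the norm of the layer, near the tile, $D^2f_k\ge2b\sigma^{-2}$ and $|Df_k|\le C_4\sigma^{-1}\e^{1-q}$. So the Hessian of the pullback is at least
$$
c_2\,b\,\sigma^{-2}-C_5\,\sigma^{-1}\e^{1-q},
$$
which is positive for small $\sigma$. Thus the closed box meets the base in a convex set. Either this set contains the concentric ball of radius $r/2$, whose interior then misses the boundary of the box, or its complement contains a ball of radius $r/4$.

If the remaining subgraph still meets $\Gamma^-$, it does so along a deep flight. Since it is connected and avoids the regular part of $\Gamma^-$, all of it flows back to the middle section of the Lorenz point. Pull it back by $J$. By the first step we get a hypersurface of bounded curvature which contains a disc of radius $c_3r$. The rest of the backward flight is regular and can run only into boundaries of boxes. We avoid these by the same convexity argument.

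It follows that $T^{-1}V$ contains an $s$-graph of radius $c_4r/\e$, which is at least $2r$ for small $\e$. After finitely many steps we reach the radius $\delta_0$.
\end{proof}

\begin{Lemma}\label{L6.5}
There is a connected graph, with the boxes as vertices, such that $m(D\cap T^{-1}D')\ge c$ for every edge $D\to D'$.
\end{Lemma}

\begin{proof}
Draw an edge if a background orbit runs from one open limit box to the other and meets no closed limit box on the way. Then an open set of orbits does so. This set persists for large $k$ and small $\zeta$, which gives the estimate.

Suppose that the boxes split into two nonempty classes with no edge between them. Let $M_1$ and $M_2$ be the unions of the background orbits which meet the open limit boxes of each class. These sets are open. They are disjoint, since otherwise their intersection would contain an orbit missing the boundaries of all limit boxes, and consecutive boxes on this orbit would be joined by edges.

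An orbit outside $M_1\cup M_2$ stays in $U'$. So it is a zero, an outgoing separatrix of a Lorenz point, or a connection between two sorting plugs. Spheres of different radii meet in codimension at least two. Hence all these orbits lie in countably many submanifolds of codimension at least two, and cannot separate $M$. This is a contradiction.
\end{proof}

\section{The Bernoulli Property}

We use two more facts about a smooth ergodic hyperbolic volume preserving flow $\varphi^t$ (see \cite{P,BP,OW}). If it is weakly mixing, then it is Bernoulli. Also, it has a local product structure on a set $\Pi$ of positive volume. That is, for $x,y\in\Pi$ there are a point $z$ and a bounded time $t_0$, depending measurably on $(x,y)$, such that the distances
$$
\dist(\varphi^tx,\varphi^tz)\quad\text{and}\quad\dist(\varphi^{-t}y,\varphi^{t_0-t}z)
$$
decay exponentially as $t\to+\infty$, uniformly on $\Pi\times\Pi$. Moreover, the preimage of a null set under $(x,y)\mapsto z$ is null.

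\begin{Proposition}\label{P7}
Let a smooth vector field $X$ on $M\subset\R^D$ preserve $\mu$, and let its flow be ergodic and hyperbolic. Then there is a polynomial $p$, positive on $M$, such that the flow of $pX$ is Bernoulli with respect to $\mu/p$.
\end{Proposition}

\begin{proof}
Normalize $\mu$. For a Lipschitz function $h$ and $x,y\in\Pi$ put
$$
P_{xy}(h)=\int_0^\infty\!\bigl(h(\varphi^tx)-h(\varphi^tz)\bigr)dt+\int_0^{t_0}\!h(\varphi^tz)\,dt
+\int_0^\infty\!\bigl(h(\varphi^{-t}y)-h(\varphi^{t_0-t}z)\bigr)dt .
$$
Then $|P_{xy}(h)|\le C\|h\|_{\rm Lip}$. If also $\varphi^ax\in\Pi$, put
$$
L^a_{xy}(h)=\int_0^ah(\varphi^tx)\,dt-P_{xy}(h)-P_{y,\varphi^ax}(h).
$$

Suppose that the flow of $pX$ has an eigenfunction $\psi$ with frequency $\lambda\ne0$. Then $|\psi|$ is constant and
$$
\psi(\varphi^ax)=\exp\Bigl(i\lambda\int_0^a\frac{dt}{p(\varphi^tx)}\Bigr)\psi(x).
$$
Two typical orbits visit a large Lusin set of $\psi$ simultaneously at arbitrarily large times, both forward and backward. It follows that $\psi(y)=\exp\bigl(i\lambda P_{xy}(1/p)\bigr)\psi(x)$ for almost all $x,y\in\Pi$. So for each $a$,
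\begin{equation}\label{ar}
\lambda\,L^a_{xy}(1/p)\in2\pi\mathbb Z\quad\text{for almost all }x\in\Pi\cap\varphi^{-a}\Pi,\ y\in\Pi .
\end{equation}

Take a large $a$ with $\mu(\Pi\cap\varphi^{-a}\Pi)>0$, and a density point $x_0$ of this set. Let $h_0$ be the distance to the arc $\varphi^{[0,a]}x_0$. The $r$-neighborhood of this arc has volume at most $Car^q$, so $\int h_0\,d\mu\ge ca^{-1/q}$. Take a polynomial $h$ with $|h-h_0|\le1/a$ and with Lipschitz constant at most $2$ on $M$. For $x$ near $x_0$, the functional $L=L^a_{xy}$ satisfies $|L(h)|/L(1)\le C/a$.

By the ergodic theorem there are a much larger $a'$ and a set of pairs $(x',y')$ of positive measure for which $L'=L^{a'}_{x'y'}$ satisfies $L'(h)/L'(1)\ge\frac12ca^{-1/q}$. Since $q\ge2$ and $a$ is large, $L(h)L'(1)\ne L(1)L'(h)$.

Put $p_s=1+sh$ for small $s$. The analytic functions $s\mapsto L(1/p_s)$ and $s\mapsto L'(1/p_s)$ have linearly independent $1$-jets at $0$. So their values are rationally independent for all but countably many $s$. By Fubini's theorem there is an $s$ for which this holds for almost all the pairs $(L,L')$ considered. For $p=p_s$ this excludes \eqref{ar}. Hence the flow of $pX$ is weakly mixing. It is also hyperbolic, so it is Bernoulli.
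\end{proof}

\section{Properties of the Local Models}

A \emph{Lorenz point} is the zero of the divergence free field $-x\cdot\partial_x+qy\,\partial_y$ on $\R^q\times\R$. Put
$$
\tau=y^2-|x|^2,\qquad \omega=x/|x|,\qquad H=y|x|^q,\qquad z=|y|^{1/q}x .
$$
The last three are first integrals, and $z=|H|^{1/q}\omega$. Away from the origin, $(\omega,H,\tau)$ is a chart on $\{\tau\le0\}$, and $(z,\tau)$ is a chart on each of the two components of $\{\tau\ge0\}$.

Let $\Sigma=\{P=0\}\subset\R^q$ be a compact regular zero set of a polynomial. The \emph{saddle} along $\Sigma\times\{0\}\subset\R^q\times\R$ is the differential of the polynomial form $tP\,\iota_{\nabla P}dx$. Project to $\Sigma$ along the gradient lines of $P$. Then this form equals $at\vol_\Sigma$, where $a$ is $P$ times a smooth nonvanishing function. So the orbits are those of $\pm(a\partial_a-t\partial_t)$. We put $H=at$ and $\tau=\pm(a^2-t^2)$. Together with the projection to $\Sigma$, these give a chart on each of the four sectors bounded by $\tau=0$.

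We call these charts, and the two charts in the next proof, \emph{half charts}.

\begin{Lemma}\label{L8.1}
For $r'>r>0$ there is a smooth closed $q$-form on $\R^q\times\R$, the plug of radius $r$, with the following properties:
\begin{itemize}
\item[(a)] it equals $dx$ outside a compact subset of $\{|x|<r',\ |t|<1\}$, and vanishes exactly on the sphere $\{|x|=r,\ t=0\}$;
\item[(b)] its holonomy from $t=-1$ to $t=1$ is $R$ for $|x|<r$ and the identity for $|x|>r$;
\item[(c)] it has a primitive which agrees along the sphere, to any given order, with a polynomial form.
\end{itemize}
\end{Lemma}

\begin{proof}
By scaling, let $r=1$. Put $u=|x|^2-1$ and $\omega=x/|x|$. Write $R=e^L$ with $L$ skew-symmetric. Let
$$
\Theta(u,t)=-\chi(u,t)\arg(u+it)/2\pi ,
$$
where $\arg\in(-\pi,\pi)$ and $\chi$ is a cutoff function which equals $1$ near the ray $\{u\le0,\ t=0\}$ and is supported close to it. The derivative $\Theta_t$ extends smoothly to the punctured plane. The field $Y=\partial_t+\Theta_t\,Lx$ preserves $u$ and is divergence free.

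On each of the half spaces $\{t\le0\}$ and $\{t\ge0\}$, the function $e^{-\Theta L}x$ is a first integral of $Y$. At $t=0$ the function $\Theta$ jumps from $1/2$ to $-1/2$ if $u<0$, and is continuous if $u>0$. So $Y$ has the holonomy in (b).

Let $\vol$ be the volume form of $S^{q-1}$. Put $\vartheta=\iota_{L\omega}\vol$, which is closed, and $V(u)=(1+u)^{q/2}/q$. Near the sphere,
$$
\iota_Y(dt\wedge dx)=V'(u)\Bigl(du\wedge\vol+\frac{u}{2\pi(u^2+t^2)}\,du\wedge dt\wedge\vartheta\Bigr).
$$
Let $\Psi$ be a radial homeomorphism of the $(u,t)$ plane which equals $(u^2+t^2)(u,t)$ near the origin, is the identity outside a small disc, and is a diffeomorphism off the origin. Let it act with $\omega$ fixed. The plug is $\Psi^*\iota_Y(dt\wedge dx)$. With $\hat u=u(u^2+t^2)$, near the sphere it equals
$$
V'(\hat u)\Bigl(d\hat u\wedge\vol+\frac{3u}{2\pi}\,du\wedge dt\wedge\vartheta\Bigr).
$$
This form is analytic and vanishes on the sphere, so (a) and (b) hold. The half charts are $(e^{-\Theta L}x,t)\circ\Psi$, with $\tau=t\circ\Psi$.

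A primitive near the sphere is $V(\hat u)\vol+W\,dt\wedge\vartheta$, where $W(u,t)$ is analytic and $W_u=3uV'(\hat u)/2\pi$. Its integral over the sphere is the volume of the unit ball, which is the flux through the disc. So it differs from a global primitive by an exact form, and therefore extends to one. It is polynomial in $\omega=x(1+u)^{-1/2}$ and analytic in $(u,t)$. Truncating its Taylor series in $(u,t)$ gives (c).
\end{proof}

\begin{Lemma}\label{L8.2}
Let $D\subset\R^q$ be a smooth convex body invariant under signed permutations of the coordinates, and fix one of $R^{\pm1}$. There is a volume preserving embedding $h$ of a neighborhood of a closed ball, with prescribed orientation, which maps the ball onto $D$ and for which $hR^{\pm1}h^{-1}$ is on $D$ a linear map $e_a\mapsto\pm e_{a+1}$, with indices modulo $q$.
\end{Lemma}

\begin{proof}
Take a radial diffeomorphism commuting with $R$ from the ball of the same volume onto $D$. Correct its Jacobian by Moser's method \cite{Mo}. In doing so, use a primitive which vanishes on the boundary and is averaged over the finite group generated by $R$. The result still commutes with $R$. Extend it to a neighborhood, and correct the Jacobian outside the ball along the rays. Since $R^{-1}$ is conjugate to $R$ in $O(q)$, composing with an orthogonal map of the ball handles $R^{-1}$. Composing with a coordinate reflection of $D$ adjusts the orientation.
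\end{proof}

\begin{Lemma}\label{L8.3}
There is $N$ such that every $\zeta\in\cE$, written in a half chart, extends by zero across the cuts and the point $z=0$ to a form of $C^2$ norm at most $C\|\zeta\|_{C^N}$. Consequently, for small $\zeta$, the holonomy of $\eta+\zeta$ through a local model is $g_+\circ J\circ g_-$. The maps $g_\pm$ are defined also on the cuts, depend continuously on $\zeta$, and are $C^2$ close to the identity.
\end{Lemma}

\begin{proof}
Let $\phi$ be the inverse of a half chart. Let $\delta$ be the distance in the chart to the missing set, which is a cut or the point $z=0$ in $\{\tau=0\}$. There is $a>0$ such that $\dist(\phi,Z)\le C\delta^{1/a}$ and the derivatives of $\phi$ of order at most three are $O(\delta^{-a})$. For the Lorenz point and the saddle this follows from the weighted homogeneity of the charts. For the plug it follows from the homogeneity of $\Psi$ and $\Theta$.

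For $j\le2$ we have $|D^j\zeta|\le C\|\zeta\|_{C^N}\dist(\cdot,Z)^{N-j}$. So for large $N$ the form $\phi^*\zeta$ and its first two derivatives are $O(\delta^2\|\zeta\|_{C^N})$. This proves the first claim.

In a half chart, $\eta$ is a constant multiple of the volume form of the transversal coordinates. Hence the orbits of $\eta+\zeta$ are tangent to a vector field which is $C^2$ close to $\partial_\tau$ up to and including $\tau=0$. The maps $g_\pm$ are the holonomies of these fields.
\end{proof}

\end{document}
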